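# Tame and wild type cones: products of simplices and Edmonds' problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Castillo, Doolittle, Goeckner, Ross and Ying asked whether products of simplices are the only simple polytopes all of whose realizations have simplicial type cones. We prove that they are. We then study the type cone of the permutohedron, the cone of submodular functions on $n$ elements. We show that it has $\tau^{(1+o(1))2^n}$ extreme rays for a constant $\tau$. The cone over every rational polytope occurs as a face, with $n$ logarithmic in the size of the polytope. Finally, deciding whether a linear inequality holds on this cone is EXPTIME-complete. This also settles the complexity of Shannon-type information inequalities, of submodular extension, and of the polymatroid bound.

## 1. Introduction

The *type cone* of a polytope is the cone of its weak Minkowski summands, modulo translations. Its extreme rays are the indecomposable summands, and its faces are the type cones of the summands [McM].

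### 1.1. Which type cones are always simplicial?

Castillo, Doolittle, Goeckner, Ross and Ying [CDGRY] proved that every polytope combinatorially isomorphic to a product of simplices has a simplicial type cone. They asked whether any other simple polytopes have this property. None do, in a strong sense.

**Theorem A.** *For a simple polytope $P$ the following are equivalent.*

1. *$P$ is combinatorially isomorphic to a product of simplices.*
2. *Every polytope combinatorially isomorphic to $P$ has a simplicial type cone.*
3. *The type cones of all polytopes projectively equivalent to $P$ have the same number of facets.*

Thus products of simplices are the only simple polytopes whose face lattice determines the face lattice of their type cone.

### 1.2. The permutohedron

We write unions by juxtaposition. For a set function $f$ and disjoint sets $A,B,C$, put
$$f(B|A)=f(AB)-f(A),\qquad \partial_if(A)=f(i|A),\qquad I(A;B|C)=f(B|C)-f(B|AC).$$
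A *square* is a family $\{C,Ci,Cj,Cij\}$. It has *directions* $i,j$, *level* $|C|+1$ and *slack* $I(i;j|C)$. It is *tight* if its slack is zero.

The function $f$ is *submodular* if all slacks are nonnegative, in which case all $I(A;B|C)\ge0$. It is *modular* if all slacks vanish. A *polymatroid* is a monotone submodular function with $f(\emptyset)=0$.

Let $\mathcal S_n$ be the cone of submodular functions on $n$ elements, modulo modular functions. It is the type cone of the permutohedron in $\mathbb R^n$, the slacks being the edge lengths of a summand. Its faces are the type cones of generalized permutohedra.

Edmonds [Ed] raised the problem of understanding the extreme rays of $\mathcal S_n$ in 1970; see [LPP, PP] for the history. Let $t_n$ be their number. The best previous bounds are due to Loho, Padrol and Poullot [LPP], who improved on work of Nguyen and of Haiman and Yao. For large $n$,
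$$2^{2^{n-2}}\le t_n\le n^{2^n}.$$
We determine the order of $\log t_n$.

**Theorem B.** *The cone $\mathcal S_n$ has at most $8^{2^n}$ extreme rays and at most $16^{2^n}$ faces. The limit $\tau=\lim t_n^{1/2^n}$ exists, and $2^{1/4}\le\tau\le8$.*

The lower bound on $\tau$ comes from [LPP]. Our next result determines which cones occur as faces of submodular cones: all pointed rational ones do.

**Theorem C.** *Let $R$ be a nonempty rational polytope, given by linear inequalities of total bit size $L$. The cone over $R$ is linearly isomorphic to a face of $\mathcal S_n$, and so to the type cone of a generalized permutohedron in $\mathbb R^n$, with $n=O(\log L)$.*

The order $\log L$ is optimal, because $\dim\mathcal S_n<2^n$.

Csirmaz [Cs] studied the largest ratio $\lambda_n=\max f(b)/f(a)$, over extreme polymatroids $f$ on $n$ elements and elements $a,b$ with $f(a)>0$. He proved $n/(2\log_2n)\le\lambda_n<2^{2^n}$. He conjectured that the growth is at least exponential, but significantly smaller than the upper bound. In fact it is doubly exponential.

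**Corollary D.** $\lambda_n\ge 2^{2^{n/4-O(1)}}$.

Our last theorem is an unconditional intractability result. Its inputs list only the sets that actually occur, as bit strings.

**Theorem E.** *The following problems are EXPTIME-complete, even when all numbers are integers written in unary.*

1. *Validity. Does a given inequality $\sum_k c_kf(S_k)\ge0$ hold for all submodular $f$? The same result holds for polymatroids, that is, for recognizing Shannon-type inequalities.*
2. *Implication. Do given equations $I(A_k;B_k|C_k)=0$ force a given square to be tight, for all submodular $f$?*
3. *Extension. Does a given partial set function extend to a submodular function?*
4. *Polymatroid bound. Is there a polymatroid $h$ with $h([n])\ge T$ that satisfies given constraints $h(B_k|A_k)\le c_k$?*

Problem 2 asks whether contracting certain families of edges of the permutohedron forces another edge to contract. It is also the implication problem for Studený's structural independence models [St].

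All four problems are solved by linear programs of exponential size (see [Ye]), and I know of no previous superpolynomial lower bound for any of them. Bhaskar and Kumar [BK] left the complexity of Problem 3 open. Im, Moseley, Ngo and Pruhs [IMNP] state as open whether Problem 4 has a polynomial-time algorithm. Hannula [Ha] proved that validity over the smaller cone of normal polymatroids is coNP-complete. By Theorem E and the time hierarchy theorem, none of the four problems is in P.

## 2. Proof of Theorem A

The implication (1)⇒(2) is the main theorem of [CDGRY]. The implication (2)⇒(3) holds because the type cone of a simple $d$-polytope with $m$ facets has dimension $m-d$. We prove (3)⇒(1).

Assume $0\in\operatorname{int}P\subset\mathbb R^d$. Let $Q=P^\circ$ have vertices $a_1,\dots,a_m$, and let $\Delta$ be its boundary complex, a simplicial complex on $[m]$. For $t\in\operatorname{int}Q$, the polytope $P_t=(Q-t)^\circ$ is the image of $P$ under the projective map $x\mapsto x/(1-\langle t,x\rangle)$. Its normal fan has rays $b_i=a_i-t$ and cones indexed by $\Delta$.

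For $h\in\mathbb R^m$, let $\varphi_h$ be the function that is linear on each cone and has $\varphi_h(b_i)=h_i$. The type cone of $P_t$ is $\{h:\varphi_h\text{ convex}\}$, modulo linear functions. Its dual cone $C_t$ lies in the space of *relations* $\{\mu:\sum\mu_ib_i=0\}$.

Let $\sigma$ be the union of two adjacent facets of $\Delta$. It indexes an affine basis. Let $\lambda^\sigma(t)\in\mathbb R^m$ be the vector of barycentric coordinates of $t$ in that basis. This is a relation with coordinate sum 1. It is positive at the two vertices outside the common ridge, because $t$ is interior to $Q$. Hence $\langle\lambda^\sigma(t),h\rangle\ge0$ says that $\varphi_h$ is convex across the corresponding wall.

Convexity can be checked wall by wall, so $C_t$ is the cone over
$$M_t=\operatorname{conv}\{\lambda^\sigma(t)\}_\sigma .$$
The facets of the type cone correspond to the vertices of $M_t$. We will use the following observation.

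$(*)$ *A relation $\mu$ whose negative support is a face of $\Delta$ lies in $C_t$.*

Indeed, put $x=\sum\mu_i^-b_i=\sum\mu_i^+b_i$. If $\varphi_h$ is convex, then $\sum\mu_i^-h_i=\varphi_h(x)\le\sum\mu_i^+h_i$.

The next lemma is a version, for real fans, of Reid's description of toric extremal rays [Re].

**Lemma 2.1.** *Let $\lambda$ be a vertex of $M_t$ with positive support $J$. Then $J$ is a minimal nonface of $\Delta$. If $\lambda\ge0$, then $J$ is disjoint from every other minimal nonface.*

*Proof.* If $J$ were a face, then $-\lambda\in C_t$ by $(*)$. This is impossible, since $-\lambda$ has coordinate sum $-1$.

Choose $h$ in the type cone with $C_t\cap h^\perp=\mathbb R_{\ge0}\lambda$. Each linear piece $\ell$ of $\varphi_h$ satisfies $\ell\le\varphi_h$. Put $T_\ell=\{i:\ell(b_i)=h_i\}$.

We claim that every $T\subseteq T_\ell$ with $J\not\subseteq T$ is a face. Write $x=\sum_{i\in T}b_i$ as $\sum_{i\in G}c_ib_i$, with $G\in\Delta$ and $c_i>0$. The relation $\mu=\mathbf 1_T-c$ lies in $C_t$ by $(*)$, and
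$$\langle\mu,h\rangle=\ell(x)-\varphi_h(x)\le0.$$
Hence $\mu=s\lambda$ with $s\ge0$. For $i\in J\setminus T$ we have $\mu_i\le0<\lambda_i$. So $s=0$ and $T=G$, proving the claim.

Write $\lambda=\lambda^\sigma(t)$. Since $\langle\lambda,h\rangle=0$, some piece $\ell$ has $T_\ell\supseteq\sigma\supseteq J$. By the claim, all proper subsets of $J$ are faces.

Suppose now that $\lambda\ge0$. For every piece $\ell$, the equation $\sum\lambda_i(h_i-\ell(b_i))=0$ forces $J\subseteq T_\ell$. Let $J'\ne J$ be a minimal nonface meeting $J$. Then $J'\setminus J$ is a face, so it lies in some $T_\ell$. Thus $J'\subseteq T_\ell$, and the claim makes $J'$ a face, a contradiction. ∎

Assume that $M_t$ has exactly $k$ vertices for every $t\in\operatorname{int}Q$. Let $\mathcal J(t)$ be the family of their positive supports. We show that $\mathcal J(t)$ is locally constant.

Fix $t_0$. For each vertex $v$ of $M_{t_0}$, choose a linear functional maximized on $M_{t_0}$ only at $v$. For $t$ near $t_0$, it is maximized on $M_t$ at a vertex $\lambda^\sigma(t)$ with $\lambda^\sigma(t_0)=v$. These $k$ vertices are distinct, so they are all the vertices of $M_t$. By continuity, the positive support of $\lambda^\sigma(t)$ contains that of $v$. Both are minimal nonfaces, so they are equal.

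Hence $\mathcal J(t)=\mathcal J$ is independent of $t$. Given $J\in\mathcal J$, take $t$ to be the barycenter of $\{a_i:i\in J\}$. It is interior to $Q$, because $J$ is a nonface. Some vertex $\lambda^\sigma(t)$ has positive support $J\subseteq\sigma$. By uniqueness of barycentric coordinates, it equals $\mathbf 1_J/|J|\ge0$. By Lemma 2.1, $J$ is disjoint from all other minimal nonfaces.

Finally, there is a strictly positive relation, and it lies in $C_t$ by $(*)$. So $\mathcal J$ covers $[m]$. The minimal nonfaces of $\Delta$ therefore partition $[m]$. This says that $\Delta$ is a join of boundaries of simplices, so $P$ is combinatorially a product of simplices. ∎

## 3. Proof of Theorem B

**Upper bounds.** Normalize $f$ to vanish on sets of size at most 1. Then $\mathcal S_n$ is a pointed, full-dimensional cone in $\mathbb R^q$, where $q=2^n-n-1$. Its dual is generated by integer vectors of $\ell_1$-norm at most 4.

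Triangulate the dual cone using these vectors. The generators of a maximal cone, together with the origin, span a lattice simplex of volume at least $1/q!$. These simplices have disjoint interiors and lie in the $\ell_1$-ball of radius 4, which has volume $8^q/q!$. So there are at most $8^q$ maximal cones.

Every face of the dual cone has the same linear span as some face of a maximal cone. Hence the dual has at most $q8^q\le8^{2^n}$ facets and at most $2^q8^q$ faces.

**Existence of the limit.** We use a form of the gluing construction of [LPP]. Let $f,f'$ be submodular functions on $N$ that span extreme rays. Let $z\notin N$ and $\alpha>0$. Define
$$\psi_i(\alpha)=\max_{S\subseteq N\setminus i}\bigl(\partial_if'(S)-\alpha\,\partial_if(S)\bigr),$$
$$F(S)=\alpha f(S),\qquad F(Sz)=f'(S)-\sum_{i\in S}\psi_i(\alpha)\qquad(S\subseteq N).$$

**Lemma 3.1.** *$F$ is submodular. If $\alpha$ is a breakpoint of one of the piecewise linear functions $\psi_i$, then $F$ spans an extreme ray.*

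*Proof.* The squares with direction $z$ have slacks
$$I(i;z|S)=\psi_i(\alpha)-\partial_if'(S)+\alpha\,\partial_if(S)\ge0. \tag{1}$$
Let $G$ be submodular and tight wherever $F$ is. Since $f$ and $f'$ are extreme, after subtracting a modular function we have
$$G(S)=af(S),\qquad G(Sz)=bf'(S)-\sum_{j\in S}m_j.$$
Every $S$ attaining the maximum in $\psi_j(\alpha)$ gives $m_j=b\,\partial_jf'(S)-a\,\partial_jf(S)$. At a breakpoint of $\psi_i$, two such sets have different values of $\partial_if$. Subtracting their equations gives $a=b\alpha$. Then $m_j=b\psi_j(\alpha)$ for all $j$, so $G=bF$. ∎

Let $i\in N$ and $\mathcal A\subseteq2^{N\setminus i}$. Call $f$ *$(i,\mathcal A)$-separated* if $\mathcal A$ contains every maximizer of $\partial_if$ and no minimizer.

Let $f,f'$ be extreme and $(i,\mathcal A)$-separated. For small $\alpha>0$, the maximum in $\psi_i(\alpha)$ is attained only at maximizers of $\partial_if'$, hence only inside $\mathcal A$. For large $\alpha$, it is attained only at minimizers of $\partial_if$, hence only outside $\mathcal A$. So $\psi_i$ has a breakpoint $\alpha>0$.

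The resulting extreme ray $F$ determines the ordered pair of rays $(f,f')$. On each half of the cube $2^{Nz}$, the function $\partial_iF$ is an increasing affine function of $\partial_if$ or of $\partial_if'$. So $F$ is $(i,\mathcal A')$-separated, where $\mathcal A'=\{S:S\setminus z\in\mathcal A\}$. Thus the number of separated rays is at least squared each time we add an element.

Every extreme ray on $k$ elements is $(i,\mathcal A)$-separated for some $i$ and some down-closed $\mathcal A$. Indeed, choose $i$ with $\partial_if$ nonconstant, and let $\mathcal A$ be its set of maximizers. By Hansel's theorem [Han], a Boolean lattice of rank $r$ has at most $3^{\binom r{\lfloor r/2\rfloor}}$ down-closed families. So a single pair $(i,\mathcal A)$ separates at least $t_k\,2^{-O(2^k/\sqrt k)}$ rays. Squaring repeatedly gives
$$2^{-n}\log_2t_n\ \ge\ 2^{-k}\log_2t_k-O(k^{-1/2})\qquad\text{for all }n\ge k.$$
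Hence the lower limit of the bounded sequence $2^{-n}\log_2t_n$ is at least its upper limit. ∎

## 4. Proofs of Theorem C and Corollary D

Call a square *even* or *odd* according to its level. For a set function $y$, let $y(\square)$ be the sum of its four values on the square $\square$.

### 4.1. A packing polytope

Let $D$ be a set of size $2m\ge2$. Let $B_D$ be the polytope of functions $y:2^D\to\mathbb R_{\ge0}$ whose sum is at most 1 on every edge $\{u,ui\}$ and on every odd square.

**Lemma 4.1.** *The cone over $B_D$ is linearly isomorphic to a face of $\mathcal S_{2m+6}$.*

*Proof.* Let $N=D\sqcup\{a,b,c,\mu_0,\mu_1,\mu_2\}$ and $n=2m+6$. We distinguish two kinds of *special* sets.

* The *data sets* are the sets $uc\mu_2$ with $u\subseteq D$.
* The *anchors* are the sets $Y_k=u_k\,c\,\mu_{k\bmod2}$ for $0\le k\le m$, where $u_k\subseteq D$ is a fixed set of size $2k$.

An anchor has even size, so it is the top or bottom of any odd square containing it. Special sets with different markers $\mu_j$ are incomparable, and anchors with the same marker differ in size by at least 4. So an odd square containing an anchor contains no other special set.

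Let $\phi$ be a function of $|S|$ with slack 1 at levels $1,3,\dots,2m+3$ and slack 0 at all other levels. For $y\ge0$ on $2^D$, let $\tilde y$ equal $y(u)$ on $uc\mu_2$, equal 1 on anchors, and vanish elsewhere. Put
$$f_y(S)=\phi(S)+(-1)^{|S|}\tilde y(S).$$
Its slack is $\tilde y(\square)$ on even squares, $1-\tilde y(\square)$ on odd squares of level at most $2m+3$, and 0 at level $2m+5$.

An odd square that meets the cube of data sets meets it in a vertex, an edge or an odd square of $2^D$. Every edge occurs: the two squares through it with second direction $a$ or $c$ have opposite parities. Hence $f_y$ is submodular exactly when $y\in B_D$.

Let $\mathcal F$ be the face of $\mathcal S_n$ on which the following squares are tight:

* even squares containing no special set;
* odd squares containing an anchor;
* squares of level $2m+5$.

It contains $f_y$ for all $y\in B_D$. We show that these functions generate it.

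Let $f\in\mathcal F$. All special sets lie in $\Omega=\{S:S\cap abc=c\}$. The complement of $\Omega$ is the union of three facets of the cube $2^N$:
$$H_1=\{c\notin S\},\qquad H_2=\{a\in S\},\qquad H_3=\{b\in S\}.$$
All even squares in these facets are tight. Consider the identity
$$I(i;j|C)+I(i;k|Cj)=I(i;k|C)+I(i;j|Ck).$$
Within a facet, it shows that a slack is unchanged when a direction of the square is exchanged with another free element. These exchanges connect all squares of a given level in that facet.

The facet $H_1$ shares squares of each level $2,\dots,n-2$ with both $H_2$ and $H_3$. Level 1 occurs only in $H_1$. Level $n-1$ occurs only in $H_2$ and $H_3$, which share such a square. So throughout the three facets, the slack is a number $\kappa_\ell$ depending only on the level $\ell$.

Let $\chi$ be a function of $|S|$ with slacks $\kappa_\ell$. Then $f-\chi$ is modular on each $H_j$. All three facets contain the set $ab$. So the modular function that agrees with $f-\chi$ at $ab$ and its $n$ neighbors agrees with it on all three facets. After subtracting that function,
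$$f=\chi+(-1)^{|S|}w,\qquad w\text{ supported on }\Omega.$$

For $S\in\Omega$, the squares through $S$ with directions $a,b$ and $a,c$ meet $\Omega$ only in $S$, and they have opposite parities. The even one has slack $w(S)$. Thus $w\ge0$, and $w$ vanishes off the special sets. The odd one gives $w(S)\le\kappa_\ell$, where $\ell$ is its level.

The tight odd squares below and above $Y_k$ give $\kappa_{2k+1}=w(Y_k)=\kappa_{2k+3}$. So $\kappa_1=\kappa_3=\dots=\kappa_{2m+3}=:\kappa$, and all other $\kappa_\ell$ vanish. If $\kappa=0$, then $f$ is modular. Otherwise $f=\kappa f_y$ modulo modular functions, with $y\in B_D$.

Finally, the linear map $(\kappa,\kappa y)\mapsto\kappa f_y$ is injective modulo modular functions, since $\kappa$ and each $\kappa y(u)$ are slacks. ∎

### 4.2. Additive systems

An *additive system* consists of variables $x_v\in[0,1]$ and equations of the forms
$$x_{v_0}=x_{v_1}+x_{v_2},\qquad x_v=0,\qquad x_v=1.$$
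Its *size* is the number of variables plus the number of equations.

**Lemma 4.2.** *The solution set of an additive system of size $s$ is affinely isomorphic to a face of $B_D$, with $|D|\le4\log_2s+O(1)$. Under this isomorphism, each coordinate $y(u)$ is $0$, $x_v$ or $1-x_v$ for some $v$.*

*Proof.* Equations $x_v=0$ and $x_v=1$ only pass to a smaller face, so we may ignore them.

Choose sets $X_1,X_2$ of size $\log_2s+O(1)$. Give the variables distinct nonempty codes $r_v\subseteq X_1$ of even size. Give the equations distinct codes $c_e\subseteq X_2$ of even size. Let $X=X_1\sqcup X_2\sqcup\{1,2,3,4,5\}$, and write its subsets as triples. We use the following subsets of $\{1,\dots,5\}$.

| $k$ | $G_k$ | $C_k$ | connectors |
|---|---|---|---|
| 0 | $\emptyset$ | $3$ | $34$ |
| 1 | $1$ | $14$ | $145,\ 1345$ |
| 2 | $2$ | $25$ | $245,\ 2345$ |

Each variable $v$ owns certain subsets of $X$, called *nodes*. It owns the row $(r_v,*,345)$, where $*$ ranges over all subsets. For each occurrence of $v$ as $v_k$ in an equation $e$, it also owns:

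* the column $(*,c_e,C_k)$;
* the gate node $(\emptyset,c_e,G_k)$;
* the nodes $(r_v,c_e,Z)$, for each connector $Z$ in line $k$ of the table.

The *gate edges* of $e$ join $(\emptyset,c_e,\emptyset)$ to $(\emptyset,c_e,1)$ and to $(\emptyset,c_e,2)$. The nodes of each variable are connected in the cube $2^X$ without using gate edges.

Nodes with different owners are at distance at least 2, unless they form a gate edge. To see this, note that the first coordinate separates row and connector nodes from those of other variables, and from all gate nodes. The second coordinate separates non-row nodes of different equations. In all remaining cases the third coordinate suffices, by the table.

Now let $D=X'\sqcup X''$ consist of two copies of $X$. For $p\subseteq X$, put $\hat p=p'\cup p''$. The *active* sets are:

* $\hat p$, for each node $p$;
* $\hat p1'$ and $\hat p2'$, for each $p=(\emptyset,c_e,\emptyset)$.

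The *marked* squares are:

* the interval $[\hat p,\hat q]$, for adjacent nodes $p\subset q$;
* the interval $[\hat p,\hat p1'2']$, for each $p=(\emptyset,c_e,\emptyset)$.

All marked squares are odd. Consider the face of $B_D$ on which $y$ vanishes off the active sets and $y(\square)=1$ on the marked squares.

An edge between nodes that is not a gate edge gives $y(\hat p)+y(\hat q)=1$. So there are numbers $x_v\in[0,1]$ such that, on the nodes of $v$, we have $y(\hat p)=x_v$ for odd $|p|$ and $y(\hat p)=1-x_v$ for even $|p|$.

Let $t_1,t_2$ be the values on the two additional active sets of an equation. Its three remaining marked squares give
$$t_1=x_{v_0}-x_{v_1},\qquad t_2=x_{v_0}-x_{v_2},\qquad t_1+t_2=x_{v_0}.$$
These are equivalent to $x_{v_0}=x_{v_1}+x_{v_2}$, $t_1=x_{v_2}$ and $t_2=x_{v_1}$.

Conversely, a solution $x$ defines in this way a function $y$ with values in $[0,1]$. We check that $y\in B_D$. Any two active sets at distance at most 2 lie in a common marked square, so their values sum to at most 1. A square containing at least three active sets contains two at distance 2. These two determine the square, so it is marked. Thus all inequalities of $B_D$ hold. ∎

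**Proof of Theorem C.** Map $R$ to its vector of inequality slacks, divided by a large enough power of 2. This identifies $R$ affinely with a set $\{z\in[0,1]^k:Az=b\}$, where the integer data have size polynomial in $L$.

Add a variable $z_0=1$, and write each equation as $\sum\alpha_iz_i=\sum\beta_iz_i$ with nonnegative integer coefficients. Divide by a power of 2 exceeding both coefficient sums. Expand the coefficients in binary, as in [DO]. Each side becomes a sum of terms $2^{-j}z_i$.

Introduce variables for these terms, using equations $t=t'+t'$, and variables for the partial sums. All new variables lie in $[0,1]$ automatically. The two sides can be equated using a variable fixed at 0. We obtain an additive system of size $L^{O(1)}$ whose solution set is affinely isomorphic to $R$. Now apply Lemmas 4.2 and 4.1. ∎

**Proof of Corollary D.** For large $k$, take the system
$$x_0=1,\qquad x_{j-1}=x_j+x_j\ \ (1\le j\le k),\qquad x_k=x+x'.$$
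Its solution set is a segment. By Lemmas 4.1 and 4.2, the endpoints give functions $f,f'$ on $n\le4\log_2k+O(1)$ elements that span distinct extreme rays. They satisfy $|f-f'|\le\varepsilon:=2^{-k}$ pointwise.

All slacks of $f$ are at most 4. The square through an anchor with directions $a,c$ has slack 1, so $\max\partial_af-\min\partial_af\ge1$.

In the notation of Lemma 3.1, $\psi_a(\alpha)$ is within $2\varepsilon$ of $\max_S(1-\alpha)\partial_af(S)$. Therefore
$$\psi_a(1+9\varepsilon)+\psi_a(1-9\varepsilon)-2\psi_a(1)\ge9\varepsilon-8\varepsilon>0.$$
So $\psi_a$ has a breakpoint $\alpha$ with $|\alpha-1|<9\varepsilon$. Let $F$ be the resulting extreme function on $Nz$.

Add a modular function so that $F(\emptyset)=0$ and $F(i\,|\,Nz\setminus i)=0$ for all $i$. Then $F$ is a polymatroid. Its polymatroid summands satisfy the same normalization, so it is an extreme polymatroid. Also $F(i)=\max\partial_iF-\min\partial_iF$ for all $i$. In particular $F(a)\ge\alpha\ge\frac12$.

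The value $F(z)$ is a sum of $n$ slacks of the form (1), each at most $4\varepsilon+36n\varepsilon$. It is positive, because $f'-\alpha f$ is not modular. Hence $\lambda_{n+1}\ge2^k/(80n^2)$. Adding elements of rank 0 shows that $\lambda_n$ is nondecreasing, and the corollary follows. ∎

## 5. Proof of Theorem E

All four problems are in EXPTIME by linear programming. For hardness, we show that polynomially many equations $I(A;B|C)=0$ can impose exponentially many prescribed inequalities.

### 5.1. A compression lemma

A *rule* on a set $W$ is a tuple $\rho=(A_0,A_1,A_2,A_3;U)$ with $U\subseteq W$ and $A_j\subseteq W\setminus U$. For a set function $g$ on $W$ and $u\subseteq U$, put
$$\rho_g(u)=g(u|A_1)+g(u|A_2)-g(u|A_0)-g(u|A_3).$$
We say that $g$ *obeys* $\rho$ if $\rho_g(u)\ge0$ for all $u\subseteq U$.

**Lemma 5.1.** *Given a list of rules on $W$, one can construct in polynomial time a set $N\supseteq W\sqcup\{d\}$, elements $r_\rho,x_\rho,y_\rho\in N$ for each rule, and a sum $E(f)$ of terms $I(A;B|C)$, with the following properties.*

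*(a) If $f$ is submodular on $N$ and $g(S)=f(dS)$, then for every rule and every $u\subseteq U$,*
$$\rho_g(u)\ge I(x_\rho;y_\rho|r_\rho u)-E(f).$$

*(b) If $g$ is submodular on $W$, has $g(\emptyset)=0$ and obeys all the rules, then there is a submodular $f$ on $N$ with $E(f)=0$ and $I(x_\rho;y_\rho|r_\rho u)=\rho_g(u)$ for all $\rho$ and $u$.*

*Proof.* **Construction.** Each rule receives four *gates*, and each gate has three new elements $r,x,y$. Those of gate 1 are $r_\rho,x_\rho,y_\rho$. We attach a symbol to each of the sets $r,rx,ry,rxy$ of each gate.

| gate | $r$ | $rx$ | $ry$ | $rxy$ |
|---|---|---|---|---|
| 1 | $\alpha$ | $k_1$ | $k_2$ | $\beta$ |
| 2 | $z_3$ | $\alpha$ | $z_1$ | $k_0$ |
| 3 | $k_3$ | $\beta$ | $z_{-1}$ | $z_{-3}$ |
| 4 | $z_3$ | $z_1$ | $z_{-1}$ | $z_{-3}$ |

We also attach $k_j$ to $dA_j$. Each of the ten symbols is now attached to exactly two sets $A,B$. For each symbol, add a new *link* element $\ell$, and include in $E$ the terms
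$$I(\ell;U|A)+I(A;U|\ell)+I(\ell;U|B)+I(B;U|\ell). \tag{2}$$
For each of gates 1, 2 and 3, include $I(x;y|r)$. For gate 4, include
$$\sum_{i\in U}\bigl(I(x;y|ri)+I(i;U\setminus i\,|\,r)+I(i;U\setminus i\,|\,rxy)\bigr). \tag{3}$$

**Proof of (a).** For $u\subseteq U$, consider the sequence
$$f(u|A),\quad f(u|\ell A),\quad f(u|\ell),\quad f(u|\ell B),\quad f(u|B).$$
Its consecutive differences are bounded in absolute value by the four terms of (2). So $|f(u|A)-f(u|B)|$ is at most (2).

For gate $t$, put
$$\Gamma_t(u)=f(u|rx)+f(u|ry)-f(u|r)-f(u|rxy)=I(x;y|ru)-I(x;y|r).$$
By the table, $\rho_g-(\Gamma_1+\Gamma_2+\Gamma_3-\Gamma_4)$ is a signed sum of the ten differences $f(u|A)-f(u|B)$. For $t=2,3$ we have $\Gamma_t(u)\ge-I(x;y|r)$.

For any set $V$ disjoint from $U$, submodularity gives
$$\sum_{i\in u}\bigl(f(i|V)-I(i;U\setminus i\,|\,V)\bigr)\le f(u|V)\le\sum_{i\in u}f(i|V).$$
Hence $\Gamma_4(u)$ is at most (3). Adding these estimates uses each term of $E$ at most once, and proves (a).

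**Proof of (b).** Let $K$ bound all $|\partial_ig|$. Interpret the symbols as functions of $u\subseteq U$:
$$k_j(u)=g(u|A_j),\qquad \alpha=k_0+2K|u|,\qquad \beta=k_3-2K|u|,\qquad z_c=cK|u|.$$
These functions are submodular and vanish at $\emptyset$. Their marginals lie in $[-3K,3K]$.

Let $\mathcal D$ be the down-closed family generated by $dW$, the sets $rxyU$ for all gates, and the sets $\ell AU$ and $\ell BU$ for all links. We first define $f$ on $\mathcal D$, checking the squares in each generating cube.

*The cube $dW$.* For $S\subseteq W$, put $f(S)=3K|S|$ and $f(dS)=g(S)$. This is submodular because $\partial_ig\le3K$.

*Gates.* Let $V\subseteq rxy$ and $u\subseteq U$. If $r\notin V$, put $f(Vu)=3K|u|$. If $r\in V$, let $f(Vu)$ be the symbol of $V$ evaluated at $u$.

Squares with both directions in $U$ have nonnegative slack. By the table, the marginals in $u$ weakly decrease as $V$ grows, which handles squares with one direction in $U$. It follows that $f(Vu)$ itself weakly decreases as $V$ grows. Since $f(Vu)$ does not depend on $V$ when $r\notin V$, this handles the directions $r,x$ and $r,y$. Finally, $I(x;y|u)=0$, while $I(x;y|ru)$ equals $\rho_g(u)\ge0$ in gate 1 and equals 0 in the other gates.

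*Links.* Let $\ell$ be the link of a symbol $k$ attached to $A$ and $B$. For $V\subseteq A$ or $V\subseteq B$, and $u\subseteq U$, put
$$f(\ell Vu)=k(u)-6K|W|\,|V|.$$
Only squares with direction $\ell$ need checking. Say $V\subseteq A$. If the other direction is $i\in U$, the slack is
$$\partial_if(Vu)-\partial_ik(u)=\partial_if(Vu)-\partial_if(Au)\ge0.$$
If it is $j\in A$, the slack is $\partial_jf(Vu)+6K|W|$. This is nonnegative, because $|f|\le3K|W|$ on the members of $\mathcal D$ with no link element.

Substituting these formulas gives $E(f)=0$.

*Extension to $2^N$.* Every $S\notin\mathcal D$ has a subset outside $\mathcal D$ of size at most 3:

* If $S$ has two link elements, take those.
* If it has exactly one, $\ell$, take $\ell$, an element outside $\ell AU$ and an element outside $\ell BU$.
* If it has none, take a gate element and an element outside that gate's set $rxyU$.

Let $\nu(S)$ count the subsets of $S$ of size at most 5 that lie outside $\mathcal D$. The slack of $-\nu$ on a square counts those such subsets of its top that contain both directions. So this slack is 0 on squares inside $\mathcal D$, and at least 1 on all other squares.

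On $\mathcal D$ we have $\nu=0$ and $|f|\le M:=9K|N|^2$. Setting $f=-4M\nu$ outside $\mathcal D$ therefore gives a submodular function. ∎

### 5.2. Encoding a computation

Fix an EXPTIME-complete language. By [CKS], it is decided by an alternating one-tape Turing machine using $s\ge2$ cells, with $s$ polynomial in the input length. We may assume that the machine branches two ways and halts on every path. Replace each step by a *round* of at most four steps:

1. a universal branching, one branch of which accepts at once;
2. the branching that chooses a transition and stores it in the state;
3. a write that leaves the state unchanged, made only if the scanned symbol differs from the required one;
4. a move of the head, together with the change of state.

Let $W$ consist of the control tokens (state, head position), the cell tokens (cell, symbol), and two further tokens $\bot$ and $\diamond$. A configuration is an $(s+1)$-subset of $W$, and each step changes just one token. Call an $(s+1)$-set *null* if it contains $\bot$.

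We use the following *inferences* $c\Leftarrow c_1,c_2$.

* If $c$ is universal, then $c_1,c_2$ are its successors.
* If $c$ is existential or deterministic, then $c_1=c_2$ is any one successor.
* If $c$ is halting and accepts, then $c_1=c_2$ is $c$ with its control token replaced by $\bot$.

The input is accepted exactly when the initial configuration is derivable from null sets. Write that configuration as $c_*=w_*u_*$, where $w_*$ is its control token.

Every inference has the form $w_0u\Leftarrow w_1u,w_2u$ for tokens $w_j$. The inferences fall into polynomially many *schemes*, determined by the control token, the scanned token and the choice of successor. For a scheme, let $U$ consist of $\diamond$, all tokens of the unscanned cells, and whichever of the control token and the scanned token is not $w_0$. The inferences of the scheme correspond to those $u\subseteq U$ for which $w_0u$ is a configuration.

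We impose the following rules. A two-term inequality is read as a rule with $A_2=A_3=A_0$.

* **(R1)** For each scheme, the rule $(w_0,w_1,w_2,w_3;U)$. In the *averaging version*, $w_3=w_0$. In the *additive version*, $w_3=\bot$.
* **(R2)** For all distinct $a,b\ne\bot$: the rule $g(u|\bot a)\ge g(u|\bot b)$ with $U=W\setminus\{\bot,a,b\}$, and the rule $g(u|a)\ge g(u|b)$ with $U=\{\bot\}$.
* **(R3)** The rule $g(u|w_*)\ge g(u|\bot)$ with $U=W\setminus\{w_*,\bot\}$.

Apply Lemma 5.1 to either version. Put $Z(f)=I(x_\rho;y_\rho|r_\rho u_*)$, where $\rho$ is (R3).

**Lemma 5.2.** *Suppose the input is accepted and $f$ is submodular. In the averaging version, $Z(f)\le(2s+6)E(f)$. In the additive version, $E(f)=0$ implies $Z(f)=0$.*

*Proof.* Write $E=E(f)$ and $g(S)=f(dS)$. Adding a modular function to $g$ does not change any $\rho_g$, so assume that $g$ vanishes on sets of size at most 1. By Lemma 5.1(a), all rules hold up to error $E$.

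By (R2), exchanging one token other than $\bot$ in a null set changes $g$ by at most $2E$. So on null sets, $g$ is within $2sE$ of $g_0:=g(\bot u_*)$. Lemma 5.1(a), applied to (R3), gives
$$Z(f)\le g(c_*)-g_0+E.$$

In the averaging version, each inference satisfies $g(c)\le\frac12(g(c_1)+g(c_2)+E)$. Descend a derivation tree of $c_*$, choosing one of the two premises at random each time, until a null set is reached. At the start of each round, the walk takes the accepting branch with probability $\frac12$. So the expected number of rounds is at most 2, and the expected number of inferences is at most 9. Hence $g(c_*)\le g_0+2sE+\frac92E$, which gives the first assertion.

In the additive version with $E=0$, each inference satisfies
$$g(c)-g_0\le(g(c_1)-g_0)+(g(c_2)-g_0).$$
Induction on the derivation gives $g(c_*)\le g_0$, so $Z(f)=0$. ∎

**Lemma 5.3.** *Suppose the input is rejected. In either version, there is a submodular $f$ with $E(f)=0$ and $Z(f)>0$.*

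*Proof.* Call a configuration *bad* if it is reachable from $c_*$ and not derivable. Let $e:2^W\to[0,1]$ vanish off the bad configurations. For bad $c$, put $e(c)=1$ in the additive version. In the averaging version, put $e(c)=2^{-p(c)}$, where $p(c)$ is the length of the longest computation path from $c$.

The function $g(S)=e(S)-|S|^2$ is submodular, since $-|S|^2$ has slack 2 everywhere. In each rule the four sets $A_j$ have equal size, so the quadratic term cancels.

If the conclusion of an inference is bad, then one of its premises is bad and has smaller $p$. This gives (R1). Rule (R2) involves no configurations, and (R3) holds because $e\ge0$. Lemma 5.1(b) now gives $f$, with $Z(f)=e(c_*)>0$. ∎

### 5.3. The four reductions

EXPTIME is closed under complement, so it suffices to reduce either acceptance or rejection to each problem.

**Validity and implication.** Use the averaging version. By Lemmas 5.2 and 5.3, the following are equivalent:

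* the input is accepted;
* $Z\le(2s+6)E$ holds for all submodular functions;
* $E=0$ implies $Z=0$ for all submodular functions.

The equation $E=0$ says that each of its terms $I(A;B|C)$ vanishes, and all coefficients are polynomially bounded. Both $E$ and $Z$ are unchanged by adding a modular function. Every submodular function can be turned into a polymatroid in this way, so the same equivalences hold for polymatroids.

**Extension.** Use the additive version, with $K=2|W|$. Let $\mathcal P$ consist of $N$ and all sets occurring in $E$ or $Z$. The formulas in the proof of Lemma 5.1(b) express $f$ on $\mathcal P$ through known constants and the values of $g$ at the sets $A_j$, $A_jU$, $\bot u_*$ and $c_*$. Of these sets only $c_*$ is a configuration: each of the others has size at most 2 or contains $\bot$ or $\diamond$.

Prescribe on $\mathcal P$ the values $v_S$ that these formulas give for $g=\mathbf 1_{\{c_*\}}-|S|^2$. They are polynomially bounded integers, computable in polynomial time. They satisfy $E=0$ and $Z=1$, because those identities follow by substitution alone.

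If the input is rejected, the function of Lemma 5.3 extends these values. If it is accepted, no submodular function does, by Lemma 5.2.

**Polymatroid bound.** The extension just constructed, and the numbers $v_S$, are bounded in absolute value by $M'=4M|N|^5$. Put $c_S=v_S+2M'|S|$ and $T=c_N$. Impose the constraints
$$h(S\,|\,\emptyset)\le c_S,\qquad h(N\setminus S\,|\,S)\le T-c_S\qquad(S\in\mathcal P).$$
If the input is rejected, then $h=f+2M'|S|$ is a polymatroid that satisfies them and has $h(N)=T$.

Conversely, a polymatroid that satisfies them and has $h(N)\ge T$ must have $h(S)=c_S$ for all $S\in\mathcal P$. Then $h-2M'|S|$ is a submodular extension of the prescribed values, so the input is rejected. This completes the proof of Theorem E. ∎

The exact value of $\tau$, and the best constant in place of $1/4$ in Corollary D, remain open.
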